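\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\begin{document}

\title{Admissible Minimax Estimation of a\\ Continuous Distribution Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An estimator of a continuous distribution function is constructed that is both
admissible and minimax. The construction works for every sample size and for a
class of invariant losses containing the Cram\'{e}r-von Mises,
Anderson-Darling and Kolmogorov-Smirnov losses. Under Cram\'{e}r-von Mises loss
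the estimator can be made strictly better than the best invariant estimator at
every distribution. At the same time, its risk on any given smooth parametric
model can be made asymptotically smaller by a fixed percentage.
\end{abstract}

\section{Introduction}

The problem studied here is the estimation of a cdf $F$ from a sample
$x=(x_{1},\ldots,x_{n})$ when it is only known that $F\in\cF$, the set of all
continuous cdf's on $\R$. The loss is one of the distances used to measure
goodness of fit, such as the Cram\'{e}r-von Mises distance
$\int(a(t)-F(t))^{2}F(dt)$ between the estimate $a$ and $F$. Two basic
requirements for an estimator are that it be minimax and that it be admissible.
The question is whether both can be met.

Aggarwal (1955) derived the best estimators among those invariant under
increasing transformations, see also Ferguson (1967). For Cram\'{e}r-von Mises
loss this is $(nF_{n}+1)/(n+2)$, where $F_{n}$ is the empirical cdf, and for
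Anderson-Darling loss it is $F_{n}$. Friedman, Gelman, and Phadia (1988) treated
Kolmogorov-Smirnov loss. Minimaxity of these estimators was established by Yu
and Chow (1991), Yu (1992) and Yu and Phadia (1992), and further losses are
covered in Jafari Jozani, Leblanc, and Marchand (2013). Brown (1988) discovered,
however, that Aggarwal's estimator is inadmissible under Cram\'{e}r-von Mises
loss, and Yu (1989) proved that $F_{n}$ is inadmissible under Anderson-Darling
loss when $n\geq3$.

These results leave open the existence of an admissible minimax estimator and,
as far as we know, none has been found for general $n$. The admissibility
theorems of Cohen and Kuo (1985), Brown (1988) and Yu (1998) concern parameter
spaces that contain discrete distributions. The standard existence argument, see
Wald (1950), uses compactness of the set of decision rules relative to a
dominating measure, and $\cF$ has no such measure. It is shown below that
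Brown's improved estimator is itself inadmissible when $n\geq2$. A second
question is whether the inadmissibility matters much, since Brown's estimator
only removes a fraction of order $1/n$ from the risk.

Both questions are answered in this paper. The line is cut into finitely many
cells and the current estimator is improved as far as possible in the resulting
multinomial problem. Then the cells are cut again. The value of the estimator at
$(x,t)$ stops changing once the cells separate $x_{1},\ldots,x_{n},t$, and the
limit is a nonrandomized Borel estimator that is minimax and admissible among
all estimators. Under Cram\'{e}r-von Mises loss the process can be started from
an estimator that shrinks toward a parametric model. The result is exactly
minimax for each $n$, while its asymptotic risk is smaller by at least 24\% at a
prescribed cdf or, alternatively, by at least 13\% at every normal distribution.

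Section 2 describes the decision problem. The multinomial problems are studied
in Section 3, and in Section 4 an arbitrary estimator is reduced to these by
Ramsey's theorem. Section 5 contains the main construction and Section 6 deals
with shrinkage. In Section 7 the construction is written as an algorithm and it
is shown that it cannot be truncated. Some special cases are given in Section 8.

\section{Invariant Losses}

An \emph{estimator} is a Borel function $d:\R^{n}\times\R\rightarrow[0,1]$ such
that $d(x,t)$ is nondecreasing in $t$. As is usual in this problem, the limits
at $\pm\infty$ need not be 0 and 1. The loss is either
\begin{equation}
L(F,a)=\int\ell(F(t),a(t))\,F(dt), \label{intloss}
\end{equation}
where $\ell:(0,1)\times[0,1]\rightarrow[0,\infty)$ is Borel and each
$\ell(u,\cdot)$ is continuous and strictly convex, or the Kolmogorov-Smirnov loss
\begin{equation}
L(F,a)=\sup_{t}|a(t)-F(t)|. \label{ksloss}
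\end{equation}
The choices $\ell(u,y)=(y-u)^{2}$ and $\ell(u,y)=(y-u)^{2}/\{u(1-u)\}$ give the
Cram\'{e}r-von Mises and Anderson-Darling losses. The risk is
$R(F,d)=E_{F}L(F,d(X,\cdot))$, and $R(d)\leq R(d')$ means that
$R(F,d)\leq R(F,d')$ for all $F\in\cF$. So $d'$ is \emph{admissible} when
$R(d)\leq R(d')$ implies $R(d)=R(d')$. Put $K=K(x,t)=\#\{j:x_{j}\leq t\}$. The
\emph{invariant} estimators are the functions of $K$. They have constant risk,
and it is assumed that this is finite for at least one of them. This holds for
the three named losses.

For $F\in\cF$ the quantile function $F^{-1}$ is strictly increasing and
$F(F^{-1}(u))=u$. Therefore $L(F,a)=\Lambda(a\circ F^{-1})$, where
$\Lambda(b)=\int_{0}^{1}\ell(u,b(u))\,du$ for (\ref{intloss}) and
$\Lambda(b)=\operatorname{ess\,sup}_{u}|b(u)-u|$ for (\ref{ksloss}). For the
latter, compare $a(t)$ with $a(F^{-1}(u))$ for $u$ just above or just below
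$F(t)$ and use monotonicity. In both cases $\Lambda$ is convex and lower
semicontinuous for convergence in $L^{1}(0,1)$. So $R(F,\cdot)$ is convex and,
by Fatou's lemma,
\begin{equation}
R(F,d)\leq\liminf_{j}R(F,d_{j})\quad\text{whenever }d_{j}\rightarrow d\text{ pointwise}.
\label{lsc}
\end{equation}
By Jensen's inequality, the risk does not increase when a randomized rule is
replaced by its mean, or when an estimator is averaged over the permutations of
$x$ to make it \emph{symmetric}. In particular, allowing randomized competitors
would not change any of the results.

Under Cram\'{e}r-von Mises loss the best invariant estimator and its risk are
\[
d_{A}(x,t)=\frac{K+1}{n+2},\qquad R_{n}=\frac{1}{6(n+2)}.
\]
For $c\in\R$ define the estimator
\[
b_{c}(x,t)=d_{A}(x,t)+\frac{1}{2(n+1)(n+2)}\sum_{j=1}^{n}\{1(t\geq c)-1(x_{j}\geq c)\}.
\]
This improvement on $d_{A}$ is due to Brown (1988). Its exact risk is needed
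later, so the calculation is included.

\begin{lemma}
\label{brown}Under Cram\'{e}r-von Mises loss,
\[
R(F,b_{c})=R_{n}-\frac{nF(c)(1-F(c))}{4(n+1)(n+2)^{2}}.
\]
\end{lemma}

\begin{proof}
Put $v=F(c)(1-F(c))$ and $h=1(t\geq c)-n^{-1}\sum_{j}1(X_{j}\geq c)$, so that
$E\int h^{2}dF=v(n+1)/n$. Since $E(F(t)-d_{A})=(2F(t)-1)/(n+2)$ and
$\int(F-d_{A})\,dF=\sum_{j}(F(X_{j})-1/2)/(n+2)$, we get
$E\int h(F-d_{A})\,dF=(v-v/2)/(n+2)$. Thus $d_{A}+\gamma h$ has risk
$R_{n}+v\{\gamma^{2}(n+1)/n-\gamma/(n+2)\}$. Take $\gamma=n/\{2(n+1)(n+2)\}$.
\end{proof}

\section{Grid Estimators and the Dirichlet Prior}

A \emph{grid} is a finite set $C=\{c_{1}<\cdots<c_{k-1}\}$. Its \emph{cells} are
$I_{1}=(-\infty,c_{1})$, $I_{2}=[c_{1},c_{2}),\ldots,I_{k}=[c_{k-1},\infty)$.
Let $M=(M_{1},\ldots,M_{k})$ be the cell counts of $x$. The \emph{type} of
$z=(x,t)$ is $(M,i,K)$, where $t\in I_{i}$. For each $M$ there are $n+k$ types,
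corresponding to the intervals into which $C$ and a sample in general position
divide the line.

Let $\cD_{C}$ be the set of estimators that depend on $z$ only through its type.
Its members are called \emph{grid estimators}. One is specified by a
nondecreasing vector in $[0,1]^{n+k}$ for each $M$, so $\cD_{C}$ is a compact
convex set of finite dimension. The invariant estimators form $\cD_{\emptyset}$,
$b_{c}\in\cD_{\{c\}}$, and $\cD_{C}\subset\cD_{C'}$ when $C\subset C'$. For
almost all $u_{1},\ldots,u_{n+1}$, the type of
$(F^{-1}(u_{1}),\ldots,F^{-1}(u_{n+1}))$ depends on $F$ only through the cell
probabilities $p=(F(I_{1}),\ldots,F(I_{k}))$. So the risk of $e\in\cD_{C}$ can
be written as $R(p,e)$.

Call $e\in\cD_{C}$ \emph{rigid} in $\cD_{C}$ if its risk is bounded and the only
$e'\in\cD_{C}$ with $R(e')\leq R(e)$ is $e$ itself. Rigid estimators can be
obtained as restricted Bayes rules, in the manner of Hodges and Lehmann (1952).
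Let $\Pi$ be the Dirichlet$(1,\ldots,1)$ prior on $p$.

\begin{lemma}
\label{rigid}Let $d\in\cD_{C}$ have bounded risk. Then $\int R(p,e)\,\Pi(dp)$
attains its minimum over $\{e\in\cD_{C}:R(e)\leq R(d)\}$, and every minimizer is
rigid in $\cD_{C}$.
\end{lemma}

\begin{proof}
By (\ref{lsc}) and Fatou's lemma, the constraint set is compact and the Bayes
risk is lower semicontinuous. So there is a minimizer $e$. Suppose
$e'\in\cD_{C}$ and $R(e')\leq R(e)$. Then $e'$ and $(e+e')/2$ are also
minimizers. For (\ref{intloss}), this forces $e'=e$, because the minimum is
finite, $\ell(u,\cdot)$ is strictly convex and every type has positive prior
predictive probability.

Now consider (\ref{ksloss}). Fix $M$ and let $a,a'\in[0,1]^{n+k}$ be the
corresponding vectors of $e,e'$. Let $0=u_{0}\leq u_{1}\leq\cdots\leq u_{n+k}=1$,
where the inner terms are the ordered values of $F$ at the sample and grid
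points. When these are distinct, the loss of $e$ is
\[
f_{u}(a)=\max_{1\leq i\leq n+k}\max(a_{i}-u_{i-1},\,u_{i}-a_{i}).
\]
Under $\Pi$ the $F(c_{i})$ are uniform order statistics. So, given $M$, the
vector $u$ is uniform on its simplex. As the three Bayes risks are equal,
$f_{u}$ is affine on the segment $[a,a']$ for almost all $u$, and by continuity
for all $u$ in the closed simplex. On this segment $f_{u}$ then agrees with one
of the affine functions in the maximum. Hence the continuous function
$u\mapsto f_{u}(a')-f_{u}(a)$ takes its values in the finite set
$\{\pm(a_{i}'-a_{i})\}$, and so is a constant $s_{M}$. At the vertex where
$u_{i-1}=0$ and $u_{i}=1$, we have $f_{u}(y)=\max(y_{i},1-y_{i})$ for
nondecreasing $y$. Therefore $|a_{i}'-a_{i}|=|s_{M}|$ for every $i$.

For $p$ with positive entries, $R(p,e')-R(p,e)=\sum_{M}P_{p}(M)s_{M}$. This
polynomial is nonpositive and has $\Pi$-integral 0, so it vanishes. The
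multinomial probabilities are linearly independent, which gives $s_{M}=0$ for
all $M$ and so $e'=e$.
\end{proof}

Rigidity is stable under small changes in the risk.

\begin{corollary}
\label{stable}Let $e$ be rigid in $\cD_{C}$ and $\delta>0$. There is a $\beta>0$
such that $\sup|e'-e|\leq\delta$ for all $e'\in\cD_{C}$ with
$R(e')\leq R(e)+\beta$.
\end{corollary}

\begin{proof}
Otherwise compactness and (\ref{lsc}) give an $e'\neq e$ in $\cD_{C}$ with
$R(e')\leq R(e)$.
\end{proof}

For any estimator $d$ put
\[
\bar{R}_{C}(p,d)=\sup\{R(F,d):F\in\cF,\ F(I_{i})=p_{i}\text{ for }i=1,\ldots,k\}.
\]
The next lemma passes from a fine grid to a coarse one while keeping one value
of the estimator. It works by restricting to a face of the simplex, a device
familiar from stepwise Bayes arguments, see Brown (1981).

\begin{lemma}
\label{face}Let $C\subset C'$ and $d\in\cD_{C'}$. Suppose that any coordinates
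of $z=(x,t)$ that share a cell of $C$ also share a cell of $C'$. Then there is
an $e\in\cD_{C}$ with $e(z)=d(z)$ and $R(p,e)\leq\bar{R}_{C}(p,d)$ for all $p$.
\end{lemma}

\begin{proof}
In each $I_{i}$ choose a cell $J_{i}$ of $C'$ containing all the coordinates of
$z$ that lie in $I_{i}$. On $(\bigcup_{i}J_{i})^{n+1}$ every $C$-type occurs and
determines the $C'$-type. So there is an $e\in\cD_{C}$ that agrees with $d$ on
this set. If $F(J_{i})=p_{i}$ for all $i$, then $R(p,e)=R(F,d)$.
\end{proof}

\section{Ramsey Reduction}

To deal with arbitrary competitors, Lemma \ref{face} has to be extended to Borel
estimators. Yu and Chow (1991, Theorem 4) showed that any estimator is close to
an invariant one under a suitably chosen distribution. This corresponds to the
case $k=1$ of part (i) below. Part (ii) is what is needed for admissibility. The
use of Ramsey's theorem to obtain rules that depend only on order is well known
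in other fields, see Moran, Snir, and Manber (1985).

Ramsey's (1930) theorem states that, for given $N$, $m$ and number of colours,
any colouring of the $N$-subsets of a large enough finite set is constant on the
$N$-subsets of some $m$-subset. It is used in the following form. Given also
$k$, there is an $m'$ with this property: if $S_{1},\ldots,S_{k}$ are disjoint
sets of size $m'$ and the $N$-subsets of their union are coloured, then $m$
points can be retained in each $S_{i}$ so that the colour of a set of $N$
retained points depends only on how many lie in each $S_{i}$. To deduce this,
number the points of each $S_{i}$. Colour $\{j_{1}<\cdots<j_{N}\}$ by the list,
over all $i_{1}\leq\cdots\leq i_{N}$, of the colours of the sets consisting of
point $j_{l}$ of $S_{i_{l}}$ for $l=1,\ldots,N$. Then split a homogeneous set of
$km$ numbers into $k$ consecutive blocks and retain the $i$-th block in $S_{i}$.

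\begin{lemma}
\label{ramsey}Let $d$ be a symmetric estimator and $C$ a grid. (i) There is an
$e\in\cD_{C}$ with $R(p,e)\leq\bar{R}_{C}(p,d)$ for all $p$. (ii) Let $G\in\cF$
give positive probability to every cell. For $G^{n+1}$-almost every $z$ whose
coordinates lie in $n+1$ different cells, the $e$ in (i) can be chosen with
$e(z)=d(z)$.
\end{lemma}

\begin{proof}
Put $N=n+1$ and, for (i), take any $G$ as in (ii). The map $G^{-1}$ sends the
interval $O_{i}=(G(c_{i-1}),G(c_{i}))$ into $I_{i}$, where $c_{0}=-\infty$ and
$c_{k}=\infty$. Let
\[
f(s_{1},\ldots,s_{N})=d(G^{-1}(s_{1}),\ldots,G^{-1}(s_{N})),
\]
and give each $s$ the type of its image. Almost every $s$ is a Lebesgue point of
$f$, namely, the mean of $|f-f(s)|$ over a cube centered at $s$ tends to 0 with
the side length. So in (ii) it can be assumed that $z$ is the image of a
Lebesgue point $s^{0}$ with coordinates in different $O_{i}$.

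Fix $m\geq2n+1$ and let $m'$ be as above for $(m+1)^{N}$ colours. Independently
draw $m'$ uniform points from a subinterval of each $O_{i}$. Almost surely the
points are distinct and every $N$-tuple of distinct points is a Lebesgue point.
In (ii), when $O_{i}$ contains a coordinate of $s^{0}$, use the subinterval of
radius $\delta$ about that coordinate. With probability tending to 1 as
$\delta\rightarrow0$, we then have $|f-f(s^{0})|\leq1/m$ at each of the
$(m')^{N}$ tuples lying in the cube of radius $\delta$ about $s^{0}$. Fix points
with these properties.

Colour an $N$-subset by the $N$ values of $\lfloor mf\rfloor$ obtained by
placing its smallest, second smallest, \ldots, largest element in the last
position. By symmetry the order of the other elements is irrelevant. The type of
a tuple determines the number of its coordinates in each $O_{i}$ and the rank of
the last coordinate. So Ramsey's theorem gives $m$ retained points in each
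$O_{i}$, and a $[0,1]$-valued function $e_{m}$ of the type, such that
$|f-e_{m}|\leq1/m$ at every tuple of distinct retained points. In (ii) also
$|e_{m}(z)-d(z)|\leq2/m$.

Along a subsequence $e_{m}$ converges to some $e$, and in (ii) $e(z)=d(z)$. As
$m\geq2n+1$, a sample with any given counts can be chosen from the retained
points so that each of the $n+k$ resulting intervals contains a further retained
point. So the monotonicity of $d$ passes to $e$, and $e\in\cD_{C}$.

Now replace the retained points by disjoint intervals inside the $O_{i}$,
centered at these points and of a common length. Take the length so small that
the mean of $|f-e_{m}|$ over each product of $N$ different intervals is at most
$2/m$. Given $p$, spread mass $p_{i}/m$ uniformly over each interval in $O_{i}$
and let $F_{m}$ be the image of this distribution under $G^{-1}$. Since $G^{-1}$
is one-to-one, $F_{m}\in\cF$, and $F_{m}(I_{i})=p_{i}$. Two of $N$ independent
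draws come from the same interval with probability at most $N^{2}/m$, so
\[
\int|d-e_{m}|\,dF_{m}^{N}\leq(2+N^{2})/m.
\]
Let $U_{1},\ldots,U_{n}$ be i.i.d. uniform$(0,1)$ and evaluate $d$ and $e$ at
the point $(F_{m}^{-1}(U_{1}),\ldots,F_{m}^{-1}(U_{n}),F_{m}^{-1}(u))$. Call the
results $y_{m}(u)$ and $y(u)$. Apart from a null set, $y$ does not depend on
$m$. The display shows that, along a further subsequence, $y_{m}\rightarrow y$
in $L^{1}(0,1)$ almost surely. Hence
\[
R(p,e)=E\Lambda(y)\leq\liminf E\Lambda(y_{m})=\liminf R(F_{m},d)\leq\bar{R}_{C}(p,d).
\]
As $e$ was chosen before $p$, the result follows.
\end{proof}

Taking $C=\emptyset$ gives, for the present class of losses, the minimax theorem
of Yu and Chow (1991), Yu (1992) and Yu and Phadia (1992).

\begin{corollary}
\label{minimax}There is a unique best invariant estimator and it is minimax.
\end{corollary}

\begin{proof}
Existence and uniqueness follow from Lemma \ref{rigid}. By Lemma
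\ref{ramsey}(i), for any symmetric $d$ some invariant estimator has risk at most
$\sup_{F}R(F,d)$.
\end{proof}

\section{Refinement Approach for Admissibility}

A rigid estimator cannot be improved using its own grid, although it may be
improved using a finer one. The following result shows that repeating this along
grids that become dense leaves no room for improvement by any estimator. Part
(ii) allows countably many improvements to be combined.

\begin{theorem}
\label{main}(i) If $d_{1}$ is a grid estimator with bounded risk, then there is
an admissible estimator $d^{\ast}$ with $R(d^{\ast})\leq R(d_{1})$. (ii) If
$d_{1},d_{2},\ldots$ are grid estimators with risks bounded by $B>0$, and
$0<\varepsilon<1$, then there are an admissible estimator $d^{\ast}$ and weights
$w_{j}>0$ such that $\sum_{j}w_{j}=1$, $w_{1}\geq1-\varepsilon$ and
$R(d^{\ast})\leq\sum_{j}w_{j}R(d_{j})$.
\end{theorem}

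\begin{proof}
In (i) put $d_{j}=d_{1}$ for all $j$ and let $B$ bound its risk. Choose grids
$C_{1}\subset C_{2}\subset\cdots$ with dense union and $d_{m}\in\cD_{C_{m}}$. By
Lemma \ref{rigid} there is an $e_{1}$, rigid in $\cD_{C_{1}}$, with
$R(e_{1})\leq R(d_{1})$. Given $e_{m}$, let $\beta_{m}$ be provided by Corollary
\ref{stable} with $\delta=1/m$. Put $\tau_{m}=0$ in (i) and
\[
\tau_{m}=2^{-m}\min(\varepsilon,\beta_{1}/B,\ldots,\beta_{m}/B)
\]
in (ii). Apply Lemma \ref{rigid} to $(1-\tau_{m})e_{m}+\tau_{m}d_{m+1}$ to obtain
$e_{m+1}$, rigid in $\cD_{C_{m+1}}$, with
\begin{equation}
R(e_{m+1})\leq(1-\tau_{m})R(e_{m})+\tau_{m}R(d_{m+1}). \label{rec}
\end{equation}
Since $B\sum_{j\geq m}\tau_{j}\leq\beta_{m}$,
\begin{equation}
R(e_{j})\leq R(e_{m})+\beta_{m}\quad\text{for all }j\geq m. \label{near}
\end{equation}

Fix $z\in\R^{n+1}$. For all large $m$, unequal coordinates of $z$ lie in
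different cells of $C_{m}$. For such an $m$ and $j\geq m$, Lemma \ref{face} and
(\ref{near}) give $e\in\cD_{C_{m}}$ with $e(z)=e_{j}(z)$ and
$R(e)\leq R(e_{m})+\beta_{m}$. Therefore $|e_{j}(z)-e_{m}(z)|\leq1/m$. In (i) the
term $\beta_{m}$ is not needed in (\ref{near}), and rigidity gives
\begin{equation}
e_{j}(z)=e_{m}(z)\quad\text{for all }j\geq m. \label{stop}
\end{equation}
So $e_{m}$ converges at every point, and the limit $d^{\ast}$ is Borel and
nondecreasing in $t$. By (\ref{lsc}) and (\ref{rec}) it satisfies the stated risk
bound, with $w_{j}=\tau_{j-1}\prod_{i\geq j}(1-\tau_{i})$ and $\tau_{0}=1$. By
(\ref{lsc}) and (\ref{near}), $R(d^{\ast})\leq R(e_{m})+\beta_{m}$ for every $m$.

Suppose that $R(d)\leq R(d^{\ast})$ and let $\bar{d}$ be the symmetrization of
$d$. Then $\bar{R}_{C_{m}}(p,\bar{d})\leq R(p,e_{m})+\beta_{m}$ for all $p$ and
$m$. Fix $F\in\cF$ and let $G$ be the average of $F$ and the $N(0,1)$ cdf. By
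Lemma \ref{ramsey}(ii) and the choice of $\beta_{m}$,
\[
|\bar{d}(z)-e_{m}(z)|\leq1/m
\]
for $G^{n+1}$-almost every $z$ whose coordinates lie in different cells of
$C_{m}$. Almost every $z$ has this property for all large $m$. So
$\bar{d}=d^{\ast}$ almost everywhere with respect to $G^{n+1}$, and hence with
respect to $F^{n+1}$. It follows that $R(F,d^{\ast})=R(F,\bar{d})\leq R(F,d)$.
As $F$ is arbitrary, $d^{\ast}$ is admissible.
\end{proof}

This answers the first question raised in Section 1.

\begin{corollary}
\label{exist}For every $n\geq1$, and each of the losses (\ref{intloss}) and
(\ref{ksloss}), there is an admissible minimax estimator.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main}(i) to the best invariant estimator and use Corollary
\ref{minimax}.
\end{proof}

\section{Shrinkage Toward a Model}

In this section the loss is Cram\'{e}r-von Mises. Let $\Theta\subset\R^{r}$ be
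open. Call $\{F_{\theta}:\theta\in\Theta\}\subset\cF$ a \emph{regular model} if
the $F_{\theta}$ are distinct and have a common support, each
$\theta\mapsto F_{\theta}(t)$ is twice continuously differentiable, and the
gradients $\nabla_{\theta}F_{\theta}(t)$, $t\in\R$, span $\R^{r}$ at every
$\theta$. The case $r=0$ is allowed and means a single, arbitrary member of
$\cF$. Put
\[
\gamma_{r}=\sum_{l\geq r+3}\frac{1}{\pi^{2}l^{2}},\qquad
\rho_{r}=1-6\gamma_{r}=\frac{6}{\pi^{2}}\sum_{l=1}^{r+2}\frac{1}{l^{2}}<1.
\]
The aim is to bring the risk on the model down to about $\rho_{r}R_{n}$ without
exceeding $R_{n}$ anywhere. Shrinkage of the kind introduced by James and Stein
(1961) is known to lower local asymptotic risk near a submodel, see Hansen
(2016). Exact minimaxity requires more, since the errors in the normal
approximation must be controlled at every $F$. Here the shrinkage is made to die
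out slightly faster than usual. The possible increase in risk is then of smaller
order than $n^{-2}$, and it is absorbed by the gain in Lemma \ref{brown}.

The first lemma provides the shrinkage function. It is based on the differential
inequality of Stein (1981), and on the decomposition of a weighted quadratic
loss into nested unweighted losses due to Bhattacharya (1966).

\begin{lemma}
\label{field}Let $\nu\geq3$ and $0<\varepsilon<1$. There is an $\eta\in(0,1/4)$
with the following property, where $\kappa=(1+2\eta)/(2+2\eta)$. For any
$\lambda_{1}\geq\cdots\geq\lambda_{\nu}\geq0$ there are a smooth
$g:\R^{\nu}\rightarrow\R^{\nu}$, a smooth bounded $\omega\geq0$ and a constant
$c$ such that

(i) $\sum_{l}\lambda_{l}(g_{l}^{2}+2\partial_{l}g_{l})\leq-\omega$,

(ii) $|g|\leq c\,\omega^{\kappa}$ and $|Dg|+|D^{2}g|+|D\omega|\leq c\,\omega$,

(iii) $E\omega(Y)\geq(1-\varepsilon)\sum_{l\geq3}\lambda_{l}$ when
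$Y\sim N_{\nu}(0,I)$.
\end{lemma}

\begin{proof}
For $3\leq j\leq\nu$ and $l\leq j$ put $Q_{j}=y_{1}^{2}+\cdots+y_{j}^{2}$,
\[
h_{j}=\eta^{\eta}(\eta+Q_{j})^{-1-\eta},\qquad g_{l}^{(j)}=-(j-2)y_{l}h_{j}.
\]
Since $Q_{j}h_{j}\leq1$ and
$\sum_{l\leq j}\partial_{l}(y_{l}h_{j})\geq(j-2-2\eta)h_{j}$,
\begin{equation}
\sum_{l\leq j}\{(g_{l}^{(j)})^{2}+2\partial_{l}g_{l}^{(j)}\}\leq-(j-2)(j-2-4\eta)h_{j}.
\label{js}
\end{equation}
Let $\alpha_{j}=\lambda_{j}-\lambda_{j+1}$, with $\lambda_{\nu+1}=0$, and define
\[
g_{l}=\sum_{j\geq\max(l,3)}\frac{\alpha_{j}}{\lambda_{l}}g_{l}^{(j)},\qquad
\omega=\sum_{j\geq3}\alpha_{j}(j-2)(j-2-4\eta)h_{j},
\]
where $g_{l}=0$ if $\lambda_{l}=0$. The weights in $g_{l}$ sum to at most 1, so
$\lambda_{l}g_{l}^{2}\leq\sum_{j}\alpha_{j}(g_{l}^{(j)})^{2}$ and (i) follows
from (\ref{js}). Up to constant factors, $|g^{(j)}|$ is bounded by
$h_{j}^{\kappa}$, while $|Dg^{(j)}|$, $|D^{2}g^{(j)}|$ and $|Dh_{j}|$ are
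bounded by $h_{j}$. Only those $j$ with $\alpha_{j}>0$ occur in $g$, and (ii)
follows. As $\eta\rightarrow0$, $h_{j}\rightarrow1/Q_{j}$, whose mean is
$1/(j-2)$. By Fatou's lemma, $\eta$ can be chosen so that
$(j-2-4\eta)Eh_{j}(Y)\geq1-\varepsilon$ for all $j$. Then (iii) holds because
$\sum_{j\geq3}\alpha_{j}(j-2)=\sum_{l\geq3}\lambda_{l}$.
\end{proof}

Shrinkage is applied to the sine components of the Cram\'{e}r-von Mises
distance, see Durbin and Knott (1972). Let
$\phi(y)=(\sqrt{2}\sin\pi ly)_{1\leq l\leq s}$, whose coordinates are
orthonormal on $[0,1]$. For $q\in\R^{k}$ write $q_{<i}=q_{1}+\cdots+q_{i-1}$ and
$\Sigma_{q}=\diag(q)-qq^{\top}$, and define the $s\times k$ matrix $A(q)$ by
\[
A(q)\xi=\sum_{i=1}^{k}q_{i}\int_{0}^{1}\phi(q_{<i}+\tau q_{i})(\xi_{<i}+\tau\xi_{i})\,d\tau.
\]
This is a smooth function of $q$. The next lemma selects the grid. The vector of
cell probabilities of $F_{\theta}$ is denoted by $p(\theta)$.

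\begin{lemma}
\label{grid}For a regular model, a compact $\Theta_{0}\subset\Theta$ and
$\varepsilon>0$, there are an $s$ and a grid with $k\geq r+4$ cells such that the
following hold on $\Theta_{0}$. The map $p(\theta)$ is one-to-one, has positive
entries and has a derivative of rank $r$. At $q=p(\theta)$ the eigenvalues
$\mu_{1}\geq\cdots\geq\mu_{s}$ of $A(q)\Sigma_{q}A(q)^{\top}$ satisfy
$\sum_{l\geq r+3}\mu_{l}\geq(1-\varepsilon)\gamma_{r}$.
\end{lemma}

\begin{proof}
Choose $s$ with $\sum_{l=r+3}^{s}(\pi l)^{-2}>(1-\varepsilon)\gamma_{r}$. Let $Z$
be a Brownian bridge, $\xi$ its increments over consecutive intervals of lengths
$q_{1},\ldots,q_{k}$ and $Z_{q}$ the corresponding linear interpolant. Then
$\xi\sim N(0,\Sigma_{q})$, $A(q)\xi=\int\phi Z_{q}$ and
$E\int(Z-Z_{q})^{2}=\sum_{i}q_{i}^{2}/6$. The covariance matrix of $\int\phi Z$
is $\diag((\pi l)^{-2})$. So the eigenvalue condition, and $k\geq r+4$, hold
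whenever $\max_{i}q_{i}<\delta$ for a suitable $\delta>0$.

Each $\theta$ has a neighborhood on which, for some grid, $p$ has entries less
than $\delta$, has a derivative of rank $r$ and is one-to-one. These properties
are kept when points are added to the grid. Cover $\Theta_{0}$ by finitely many
such neighborhoods and take the union of the grids. The pairs in
$\Theta_{0}^{2}$ that do not lie in a common neighborhood form a compact set. As
$F_{\theta}\neq F_{\theta'}$ for these, finitely many further grid points
separate them all. Finally, because the support is common, a cell has
probability 0 for all $\theta$ or for none. Merge the null cells with their
neighbors.
\end{proof}

These ingredients lead to a minimax grid estimator with the required risk.

\begin{proposition}
\label{stein}For a regular model, a compact $\Theta_{0}\subset\Theta$ and
$0<\varepsilon<1/6$, there are grid estimators $\hat{d}_{n}$ such that
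$R(\hat{d}_{n})\leq R_{n}$ for all large $n$ and
\[
\limsup_{n\rightarrow\infty}\sup_{\theta\in\Theta_{0}}
R(F_{\theta},\hat{d}_{n})/R_{n}\leq\rho_{r}+2\varepsilon.
\]
\end{proposition}

\begin{proof}
Take $s$ and $C$ from Lemma \ref{grid}, put $\nu=k-1-r$, and take $\eta,\kappa$
from Lemma \ref{field}. Note that $1/2<\kappa<3/4$. Functions of $q$ are defined
on the hyperplane $\sum_{i}q_{i}=1$ and differentiated along
$T=\{\xi:\sum_{i}\xi_{i}=0\}$, which contains the range of $\Sigma_{q}$. The
constants implied by $\lesssim$ and $O(\cdot)$ do not depend on $n$, $F$ or the
data, and $n$ is assumed large.

\emph{Step 1: local construction.} Fix $q_{0}=p(\theta_{0})$ with
$\theta_{0}\in\Theta_{0}$, and write $A,\Sigma$ for the values at $q_{0}$. As
$\Sigma$ is positive definite on $T$, there is a $\nu\times k$ matrix $J$ with
$J\,Dp(\theta_{0})=0$ and $J\Sigma J^{\top}=I$. Put $B=A\Sigma J^{\top}$. After
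multiplying $J$ on the left by an orthogonal matrix,
$B^{\top}B=\diag(\lambda_{1},\ldots,\lambda_{\nu})$ with nonincreasing entries.
Now $\Sigma^{1/2}J^{\top}J\Sigma^{1/2}$ is the orthogonal projection onto a
subspace of $T$ of codimension $r$. So $A\Sigma A^{\top}-BB^{\top}$ has rank at
most $r$, and Weyl's inequality gives $\lambda_{l}\geq\mu_{l+r}$, where both
lists are extended by zeros. Therefore
$\sum_{l\geq3}\lambda_{l}\geq(1-\varepsilon)\gamma_{r}$. Let $g,\omega$ be given
by Lemma \ref{field} for these $\lambda_{l}$.

As $p$ is an immersion and is one-to-one on the compact set $\Theta_{0}$, there
is a $C^{2}$ map $v$ from a neighborhood of $q_{0}$ to $\R^{\nu}$ that vanishes
at the points of $p(\Theta_{0})$ and has $Dv(q_{0})=J$ on $T$. Choose an open
ball $O$ about $q_{0}$, with closure inside this neighborhood and inside the
open simplex, such that for all $q\in O$ and $y\in\R^{\nu}$,
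\begin{gather}
|Bg(y)|^{2}+2\tr\{A(q)^{\top}B\,Dg(y)\,Dv(q)\Sigma_{q}\}\leq-(1-\varepsilon)\omega(y),
\label{local}\\
E\omega(Y_{q})\geq(1-3\varepsilon)\gamma_{r},\quad\text{where }
Y_{q}\sim N(0,Dv(q)\Sigma_{q}Dv(q)^{\top}). \label{gain}
\end{gather}
At $q_{0}$ the left side of (\ref{local}) is the sum in Lemma \ref{field}(i).
Since $|Dg|\leq c\,\omega$, (\ref{local}) holds near $q_{0}$ for all $y$.
Likewise, (\ref{gain}) holds near $q_{0}$ by Lemma \ref{field}(iii) and
continuity.

\emph{Step 2: patching.} Cover $p(\Theta_{0})$ by finitely many such balls
$O_{a}$, $a\geq1$, with associated $B_{a},g_{a},\omega_{a},v_{a}$. Let $\cK$ be
the union of their closures. Take a smooth partition of unity
$(\chi_{a})_{a\geq0}$ in which $\chi_{0}$ vanishes on $p(\Theta_{0})$ and, for
$a\geq1$, $\chi_{a}$ has compact support in $O_{a}$. For $a\geq1$ put
$\psi_{a}=\chi_{a}^{4}/\sum_{b\geq0}\chi_{b}^{4}$. Then $\sum_{a}\psi_{a}\leq1$,
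with equality on $p(\Theta_{0})$, and
$|D\psi_{a}|\lesssim\psi_{a}^{3/4}\leq\psi_{a}^{\kappa}$. Define
\[
u(q)=\frac{1}{\sqrt{n}}\sum_{a}\psi_{a}(q)B_{a}g_{a}(\sqrt{n}\,v_{a}(q)),\qquad
\Omega(q)=\sum_{a}\psi_{a}(q)\omega_{a}(\sqrt{n}\,v_{a}(q)).
\]
Then $\Omega\lesssim1$, and Lemma \ref{field}(ii) and the product rule give
\begin{gather}
|u|+\Big|Du-\sum_{a}\psi_{a}B_{a}\,Dg_{a}\,Dv_{a}\Big|\lesssim n^{-1/2}\Omega^{\kappa},
\qquad|Du|\lesssim\Omega^{\kappa},\label{first}\\
|u|+|Du|+|D^{2}u|\lesssim n^{1/2}\Omega+\Omega^{\kappa}+n^{-1/2}
\lesssim n^{1/2}\Omega+n^{-1/2}. \label{second}
\end{gather}
The last step uses $\Omega^{\kappa}\lesssim\Omega^{1/2}$. Since
$|D\omega_{a}|\lesssim\omega_{a}$ and $\psi_{a}$ is Lipschitz,
\begin{equation}
\Omega(q')\lesssim\Omega(q)+1/n\quad\text{when }|q'-q|\leq2/n. \label{shift}
\end{equation}
By convexity of $|\cdot|^{2}$, (\ref{local}) and (\ref{first}),
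\begin{equation}
n|u|^{2}+2\tr\{A(q)^{\top}Du\,\Sigma_{q}\}
\leq-(1-\varepsilon)\Omega+O(n^{-1/2}\Omega^{\kappa}). \label{ineq}
\end{equation}

\emph{Step 3: the risk.} Put $\hat{p}=M/n$ and
$d=d_{A}+u(\hat{p})^{\top}\phi(d_{A})$. As $|u|\lesssim n^{-1/2}$, the map
$y\mapsto y+u^{\top}\phi(y)$ is increasing and fixes 0 and 1, so $d\in\cD_{C}$.
Let $F$ have cell probabilities $p$ and let $X_{0}\sim F$ be independent of the
sample, so that $R(F,d)=E(d(X,X_{0})-F(X_{0}))^{2}$. Given $M$ and
$X_{0}\in I_{i}$, the number $j$ of observations in $I_{i}$ below $X_{0}$ is
uniform on $\{0,\ldots,M_{i}\}$. Given $j$ as well, and with
$\tau=(j+1)/(M_{i}+2)$, the mean of $F(X_{0})$ is $p_{<i}+\tau p_{i}$, while
$d_{A}=y_{i}(\tau)+O(1/n)$ for $y_{i}(\tau)=\hat{p}_{<i}+\tau\hat{p}_{i}$. Either
$u=u(\hat{p})=0$, or $\hat{p}\in\cK$ and every $M_{i}$ is of order $n$. So, with
$\xi=\hat{p}-p$, the conditional difference given $M$ between the risks of $d$
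and $d_{A}$ is
\[
\sum_{i}p_{i}\int_{0}^{1}\Big[\{u^{\top}\phi(y_{i}(\tau))\}^{2}
+2u^{\top}\phi(y_{i}(\tau))(\xi_{<i}+\tau\xi_{i})\Big]d\tau+O(|u|/n).
\]
Replacing the factors $p_{i}$ by $\hat{p}_{i}$, and writing
$W(q)=A(q)^{\top}u(q)$, gives
\begin{equation}
R(F,d)-R_{n}=E\big\{|u|^{2}+2W(\hat{p})^{\top}\xi
+O(|u|^{2}|\xi|+|u||\xi|^{2}+|u|/n)\big\}. \label{expand}
\end{equation}

Let $\zeta$ be the indicator vector of the cell containing $X_{1}$, minus $p$.
It has mean 0 and covariance $\Sigma_{p}$, and it is independent of
$p'=\hat{p}-\zeta/n$. By exchangeability and Taylor's theorem about $p'$,
\begin{align*}
nE\,W(\hat{p})^{\top}\xi&=nE\{W(\hat{p})-W(p')\}^{\top}\zeta\\
&=E\tr\{DW(p')\Sigma_{p}\}+O(EH/n)\\
&=E\tr\{DW(\hat{p})\Sigma_{p}\}+O(EH/n),
\end{align*}
where $H$ is the supremum of $|D^{2}W|$ within distance $2/n$ of $\hat{p}$. By
(\ref{second}) and (\ref{shift}),
$H\lesssim(n^{1/2}\Omega(\hat{p})+n^{-1/2})1(\hat{p}\in\cK)$. Also
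\[
\tr\{DW(\hat{p})\Sigma_{p}\}=\tr\{A(\hat{p})^{\top}Du\,\Sigma_{\hat{p}}\}+O(|u|+|Du||\xi|).
\]
Put $V=1+n|\xi|^{2}$, so that $|\xi|\leq n^{-1/2}V$. Substituting in
(\ref{expand}), and using (\ref{first}) and (\ref{ineq}),
\[
n(R(F,d)-R_{n})\leq E\big\{-(1-\varepsilon)\Omega
+O(n^{-1/2}\Omega^{\kappa}V+n^{-3/2})1(\hat{p}\in\cK)\big\},
\]
where $\Omega=\Omega(\hat{p})$. Since $1/(1-\kappa)=2+2\eta$, Young's inequality
bounds any fixed multiple of $n^{-1/2}\Omega^{\kappa}V$ by
$\varepsilon\Omega+O(n^{-1-\eta}V^{3})$.

The moments of $V$ are bounded uniformly in $n$ and $p$. The nonnegative
variable $M_{1}(M_{1}-1)(n-M_{1})(n-M_{1}-1)$ is of order $n^{4}$ when
$\hat{p}\in\cK$, and its mean is at most $n^{4}p_{1}^{2}(1-p_{1})^{2}$. So
$P(\hat{p}\in\cK)\lesssim p_{1}^{2}(1-p_{1})^{2}$, and the Cauchy-Schwarz
inequality gives $EV^{3}1(\hat{p}\in\cK)\lesssim p_{1}(1-p_{1})$. Therefore
\begin{equation}
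n(R(F,d)-R_{n})\leq-(1-2\varepsilon)E\Omega(\hat{p})+O(n^{-1-\eta})\,p_{1}(1-p_{1}).
\label{almost}
\end{equation}

\emph{Step 4: conclusion.} Let
$\hat{d}_{n}=(1-\varepsilon)d+\varepsilon b_{c_{1}}\in\cD_{C}$. By Lemma
\ref{brown}, $n(R(F,b_{c_{1}})-R_{n})\leq-p_{1}(1-p_{1})/(5n)$ for large $n$. So
convexity and (\ref{almost}) show that, for all $n$ beyond a bound not depending
on $F$,
\[
n(R(F,\hat{d}_{n})-R_{n})\leq-(1-3\varepsilon)E\Omega(\hat{p})\leq0.
\]
Now let $F=F_{\theta_{n}}$, where $\theta_{n}\rightarrow\theta$ in $\Theta_{0}$.
Then $\hat{p}\rightarrow p(\theta)$ in probability. If $\psi_{a}(p(\theta))>0$,
then $v_{a}(p(\theta_{n}))=0$ for large $n$. By the central limit theorem and
the delta method, $\sqrt{n}\,v_{a}(\hat{p})$ then converges in distribution to
the normal law in (\ref{gain}) with $q=p(\theta)$. As the $\omega_{a}$ are
bounded and continuous, and $\sum_{a}\psi_{a}(p(\theta))=1$, it follows that
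$\lim E\Omega(\hat{p})\geq(1-3\varepsilon)\gamma_{r}$. By compactness of
$\Theta_{0}$, the upper limit in the statement is at most
$1-6(1-6\varepsilon)\gamma_{r}$. This is at most $\rho_{r}+2\varepsilon$, because
$6\gamma_{r}<1/4$.
\end{proof}

Combining this with Theorem \ref{main} answers the second question raised in
Section 1.

\begin{theorem}
\label{both}Consider Cram\'{e}r-von Mises loss and a regular model of dimension
$r\geq0$. There are admissible minimax estimators $d_{n}^{\ast}$ such that
\[
R(F,d_{n}^{\ast})<\frac{1}{6(n+2)}\quad\text{for every }n\geq1\text{ and }F\in\cF
\]
and, for every compact $\Theta_{0}\subset\Theta$,
\[
\limsup_{n\rightarrow\infty}\sup_{\theta\in\Theta_{0}}
6(n+2)R(F_{\theta},d_{n}^{\ast})\leq\frac{6}{\pi^{2}}\sum_{l=1}^{r+2}\frac{1}{l^{2}}.
\]
\end{theorem}

\begin{proof}
Let $\Theta_{1}\subset\Theta_{2}\subset\cdots$ be compact subsets of $\Theta$
whose interiors cover $\Theta$. By Proposition \ref{stein} there are
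$n_{1}<n_{2}<\cdots$ such that, for $n_{m}\leq n<n_{m+1}$, some grid estimator
$d_{1}$ has risk at most $R_{n}$ on $\cF$ and at most $(\rho_{r}+1/m)R_{n}$ on
$\Theta_{m}$. For $n<n_{1}$ take $d_{1}=d_{A}$. Let $d_{2},d_{3},\ldots$ be the
estimators $b_{c}$ with $c$ rational, and let $d_{n}^{\ast}$ be given by Theorem
\ref{main}(ii) with $\varepsilon=1/(n+1)$. Every $F\in\cF$ has $0<F(c)<1$ for
some rational $c$, so Lemma \ref{brown} gives the strict inequality. Minimaxity
follows from Corollary \ref{minimax}. For $n_{m}\leq n<n_{m+1}$, the risk on
$\Theta_{m}$ is at most $(\rho_{r}+1/m+1/(n+1))R_{n}$.
\end{proof}

\section{Computations}

Although the estimator in Corollary \ref{exist} is defined as a limit,
(\ref{stop}) shows that each of its values is reached after finitely many steps.
Fix an enumeration of the rationals, not depending on the data.\bigskip

\noindent\textbf{Algorithm A: Evaluating an admissible minimax estimator at
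$(x,t)$}\smallskip

\noindent1. Put $C=\emptyset$ and let $e$ be the best invariant
estimator.\smallskip

\noindent2. If unequal members of $x_{1},\ldots,x_{n},t$ lie in different cells
of $C$, return $e(x,t)$.\smallskip

\noindent3. Add the next rational to $C$.\smallskip

\noindent4. Minimize the Dirichlet$(1,\ldots,1)$ Bayes risk over
$\{e'\in\cD_{C}:R(e')\leq R(e)\}$, taking the minimizer of least Euclidean norm
if there are several.\smallskip

\noindent5. Replace $e$ by the minimizer and go to step 2.\bigskip

Step 4 is a convex program in $(n+k)\binom{n+k-1}{n}$ variables with one
constraint for each $p$, so it is natural to ask for something simpler. The
following result rules out the obvious candidates.

\begin{proposition}
\label{rough}Consider Cram\'{e}r-von Mises loss. Suppose that
$|d-d_{A}|\leq1/\{7(n+2)\}$ on $I^{n+1}$ for a nonempty open interval $I$. If (i)
$n\geq3$, or (ii) $n\geq2$ and $I$ is unbounded below, then $d$ is inadmissible.
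\end{proposition}

\begin{proof}
Fix $c\in I$. Define $m$ and $\delta\in\R^{n+1}$ by $m=2$,
$\delta=(1,-2,2,-1,0,\ldots,0)$ in (i), and by $m=1$,
$\delta=(-2,2,-1,0,\ldots,0)$ in (ii). Let $S$ be the set of points of $I^{n+1}$
with exactly $m$ coordinates less than $c$, and put
$h(x,t)=\delta_{K+1}1_{S}(x,t)$. As a function of $t$, $h$ can only jump down at
a sample point in $I$, and only when $x\in I^{n}$. Such a jump is at most 4,
while $d$ jumps up there by at least $5/\{7(n+2)\}$. Also, on $I^{n+1}$ the
distance of $d$ from 0 and 1 is at least $6/\{7(n+2)\}$. So $d+\varepsilon h$ is
an estimator for $\varepsilon=1/\{70(n+2)\}$.

Let $X_{0}\sim F$ be independent of $X$. Given $(X,X_{0})\in S$, the rank $K+1$
of $X_{0}$ is uniform on $\{1,\ldots,n+1\}$. With $P=F(c)$, the conditional means
of $F(X_{0})$ at the lowest ranks have the form
$P-2\alpha,P-\alpha,P+\beta,P+2\beta$ in (i), and $P/2,P+\beta,P+2\beta$ in (ii).
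These are orthogonal to $\delta$, so $E\,h(X,X_{0})F(X_{0})=0$. Moreover
$\sum_{j}j\delta_{j}=-1$, $\sum_{j}|\delta_{j}|\leq6$ and
$\sum_{j}\delta_{j}^{2}\leq10$. Therefore
\[
R(F,d+\varepsilon h)-R(F,d)\leq\frac{F^{n+1}(S)}{n+1}
\Big\{10\varepsilon^{2}-\frac{2\varepsilon}{7(n+2)}\Big\}
=-\frac{10\varepsilon^{2}F^{n+1}(S)}{n+1},
\]
and $F^{n+1}(S)>0$ whenever $F$ has full support.
\end{proof}

A minimax grid estimator agrees with $d_{A}$ on $I_{1}^{n+1}$, by Lemma
\ref{face} with $C=\emptyset$ and the uniqueness in Corollary \ref{minimax}. So
for $n\geq2$ no minimax grid estimator is admissible, and Algorithm A cannot be
stopped at a fixed grid.

Smooth corrections to $d_{A}$ fail as well. Suppose $d$ is minimax and $d-d_{A}$
is continuous at some point $(c,\ldots,c)$, with value $\gamma$ there. As $F$
concentrates at $c$, $R(F,d)\rightarrow R_{n}+\gamma^{2}$. Hence $\gamma=0$, and
$d$ is inadmissible if $n\geq3$.

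\section{Examples}

\noindent\textbf{Example 1.} \textit{Brown's estimator.}

By Proposition \ref{rough}(ii), $b_{c}$ is inadmissible under Cram\'{e}r-von
Mises loss for $n\geq2$. For $n=1$ it is admissible, so the restriction on $n$
is needed. To see this, let $c\in C$ and $e\in\cD_{C}$. For points $y<y'$ in
cells $i\leq j$ write $e_{ij}=(e(y',y),e(y,y'))$. When $i<j$, this pair enters
the risk only through the term $p_{i}p_{j}|e_{ij}-m_{ij}|^{2}$, where
$m_{ij}=(p_{<i}+p_{i}/2,\,p_{<j}+p_{j}/2)$.

Suppose $R(e)\leq R(b_{c})$. Taking $p_{i}=1$ gives $e_{ii}=(1/3,2/3)$. For cells
on opposite sides of $c$, taking $p_{i}=p_{j}=1/2$ then gives
$e_{ij}=(1/4,3/4)$. For two cells to the left of $c$, take $p_{i}=2/3$, let
$p_{j}\downarrow0$ and put the remaining mass in one cell on the right. This
gives $e_{ij}=(1/3,2/3)$, and two cells to the right are treated symmetrically.
So $e=b_{c}$, and the construction in Theorem \ref{main}(i) started from $b_{c}$
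returns $b_{c}$.\smallskip

\noindent\textbf{Example 2.} \textit{Anderson-Darling loss.}

Here the best invariant estimator is $F_{n}$, with risk $1/n$. By Corollary
\ref{exist} there is an admissible estimator with risk at most $1/n$ on $\cF$.
For $n\geq3$ its risk must be smaller than $1/n$ somewhere, since $F_{n}$ is then
inadmissible by Yu (1989). So the empirical cdf is dominated by an admissible
estimator.\smallskip

\noindent\textbf{Example 3.} \textit{Some standard models.}

For a single cdf, Theorem \ref{both} applies with
$\rho_{0}=15/(2\pi^{2})<0.760$. The location normal and scale exponential models
are regular with $r=1$, and $\rho_{1}=49/(6\pi^{2})<0.828$. For the
location-scale normal model, the gradient of $F_{\theta}(t)$ with respect to
$(\mu,\sigma)$ is a nonzero multiple of $(1,(t-\mu)/\sigma)$. So this model is
regular with $r=2$, and $\rho_{2}=205/(24\pi^{2})<0.866$. There is thus an
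admissible estimator that is strictly better than $d_{A}$ at every continuous
cdf, and asymptotically better by more than 13\% whenever the data are normal.

\section{Conclusions}

Admissible minimax estimators of a continuous cdf have been shown to exist for
all sample sizes and all the losses of Section 2. Under Cram\'{e}r-von Mises
loss, Brown's improvement on the best invariant estimator, though small, leaves
enough room for shrinkage that lowers the risk by a fixed percentage on a
parametric model and preserves exact minimaxity.

The estimators are defined through convex programs of rapidly growing size, and
no claim is made that they are practical for large samples. Nor is the constant
$\rho_{r}$ claimed to be the best possible. Theorem \ref{main} applies to grid
estimators, and it is not settled here whether every Borel estimator is matched
or dominated by an admissible Borel estimator.

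\section{References}

\noindent Aggarwal, O. P. (1955). Some minimax invariant procedures for
estimating a cumulative distribution function. \emph{Annals of Mathematical
Statistics}, 26, 450--463.\smallskip

\noindent Bhattacharya, P. K. (1966). Estimating the mean of a multivariate
normal population with general quadratic loss function. \emph{Annals of
Mathematical Statistics}, 37, 1819--1824.\smallskip

\noindent Brown, L. D. (1981). A complete class theorem for statistical problems
with finite sample spaces. \emph{Annals of Statistics}, 9, 1289--1300.\smallskip

\noindent Brown, L. D. (1988). Admissibility in discrete and continuous
invariant nonparametric estimation problems and in their multinomial analogs.
\emph{Annals of Statistics}, 16, 1567--1593.\smallskip

\noindent Cohen, M. P., and Kuo, L. (1985). The admissibility of the empirical
distribution function. \emph{Annals of Statistics}, 13, 262--271.\smallskip

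\noindent Durbin, J., and Knott, M. (1972). Components of Cram\'{e}r-von Mises
statistics. I. \emph{Journal of the Royal Statistical Society}, B, 34,
290--307.\smallskip

\noindent Ferguson, T. S. (1967). \emph{Mathematical Statistics: A Decision
Theoretic Approach}. Academic Press, New York.\smallskip

\noindent Friedman, Y., Gelman, A., and Phadia, E. (1988). Best invariant
estimation of a distribution function under the Kolmogorov-Smirnov loss
function. \emph{Annals of Statistics}, 16, 1254--1261.\smallskip

\noindent Hansen, B. E. (2016). Efficient shrinkage in parametric models.
\emph{Journal of Econometrics}, 190, 115--132.\smallskip

\noindent Hodges, J. L., and Lehmann, E. L. (1952). The use of previous
experience in reaching statistical decisions. \emph{Annals of Mathematical
Statistics}, 23, 396--407.\smallskip

\noindent Jafari Jozani, M., Leblanc, A., and Marchand, \'{E}. (2013). On
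continuous distribution functions, minimax and best invariant estimators, and
integrated balanced loss functions. arXiv:1308.1815.\smallskip

\noindent James, W., and Stein, C. (1961). Estimation with quadratic loss. In
\emph{Proceedings of the Fourth Berkeley Symposium on Mathematical Statistics
and Probability}, 1, 361--379.\smallskip

\noindent Moran, S., Snir, M., and Manber, U. (1985). Applications of Ramsey's
theorem to decision tree complexity. \emph{Journal of the ACM}, 32,
938--949.\smallskip

\noindent Ramsey, F. P. (1930). On a problem of formal logic. \emph{Proceedings
of the London Mathematical Society}, 30, 264--286.\smallskip

\noindent Stein, C. (1981). Estimation of the mean of a multivariate normal
distribution. \emph{Annals of Statistics}, 9, 1135--1151.\smallskip

\noindent Wald, A. (1950). \emph{Statistical Decision Functions}. Wiley, New
York.\smallskip

\noindent Yu, Q. (1989). Inadmissibility of the empirical distribution function
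in continuous invariant problems. \emph{Annals of Statistics}, 17,
1347--1359.\smallskip

\noindent Yu, Q. (1992). Minimax invariant estimator of a continuous
distribution function. \emph{Annals of the Institute of Statistical
Mathematics}, 44, 729--735.\smallskip

\noindent Yu, Q. (1998). Admissibility of the best invariant estimator of a
discrete distribution function. \emph{Statistica Sinica}, 8, 377--392.\smallskip

\noindent Yu, Q., and Chow, M. (1991). Minimaxity of the empirical distribution
function in invariant estimation. \emph{Annals of Statistics}, 19,
935--951.\smallskip

\noindent Yu, Q., and Phadia, E. (1992). Minimaxity of the best invariant
estimator of a distribution function under the Kolmogorov-Smirnov loss.
\emph{Annals of Statistics}, 20, 2192--2195.

\end{document}
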